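\documentclass{article}
\usepackage{amsmath,amssymb,latexsym}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\usepackage{titlesec}
\titleformat{\part}{\normalfont\LARGE\bfseries}{}{0pt}{\partname~\thepart:\ }

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\F{{\mathbb F}}
\def\P{{\mathbb P}}
\def\cO{{\mathcal O}}
\def\cQ{{\mathcal Q}}
\def\GL{{\rm GL}}
\def\SL{{\rm SL}}
\def\Aut{{\rm Aut}}
\def\Stab{{\rm Stab}}
\def\ct{{\rm ct}}
\def\diag{{\rm diag}}
\def\wt{\widetilde}
\def\wh{\widehat}
\def\ol{\overline}

\newtheorem{Theorem}{Theorem}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newenvironment{proof}{\noindent{\bf Proof:}}{\hfill$\Box$\vspace{2ex}}

\title{Secondary terms for quartic fields via a sieve modulo $p$}
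\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Shankar and Tsimerman showed that the smoothed count of quartic fields with finitely many prescribed completions has an expansion in $X$, $X^{5/6}\log X$ and $X^{5/6}$, with error $O(X^{13/16+o(1)})$. We give a short proof of this theorem, with the smaller error $O(X^{4/5+o(1)})$.

The usual sieve for maximal orders works modulo $p^2$. We replace it by an exact identity modulo $p$, which expresses the fact that random elements of a maximal order generate exactly one suborder.
\end{abstract}

\tableofcontents

\part{Introduction}

\section{Statements of the results}

Let $N_n(X)$ be the number of degree-$n$ number fields $K$ with $|\Delta(K)|\leq X$. How precisely can this function be described? Its leading term was found by Davenport--Heilbronn \cite{DH} for $n=3$, by Cohen--Diaz y Diaz--Olivier \cite{CDO} and Bhargava \cite{B4} for $n=4$, and by Bhargava \cite{B5} for $n=5$. For $n=3$ there is a second term of size $X^{5/6}$, by independent work of Bhargava--Shankar--Tsimerman \cite{BST} and Taniguchi--Thorne \cite{TT}. The quartic analogue, for smoothed counts, is the main theorem of Shankar--Tsimerman \cite{ST1}. The purpose of this article is to prove it more simply.

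Fix a finite set $S$ of places of $\Q$ and, for each $v\in S$, a set $\Sigma_v$ of \'etale quartic $\Q_v$-algebras. Write $F(\Sigma)$ for the set of isomorphism classes of quartic fields whose completion at each $v\in S$ belongs to $\Sigma_v$. For a function $\psi$ on $\R_{\geq0}$, put
\begin{equation*}
N_\Sigma(\psi,X):=\sum_{K\in F(\Sigma)}\psi\Bigl(\frac{|\Delta(K)|}{X}\Bigr).
\end{equation*}

\begin{Theorem}\label{thm:main}
For every $\Sigma$ and every smooth, compactly supported $\psi:\R_{\geq0}\to\R$, there are constants $C_1(\Sigma,\psi)$, $C'_{5/6}(\Sigma,\psi)$ and $C_{5/6}(\Sigma,\psi)$ such that
\begin{equation*}
N_\Sigma(\psi,X)=C_1(\Sigma,\psi)X+C'_{5/6}(\Sigma,\psi)X^{5/6}\log X+C_{5/6}(\Sigma,\psi)X^{5/6}+O(X^{4/5+o(1)}).
\end{equation*}
\end{Theorem}

With $13/16$ in place of $4/5$, this is \cite[Theorem 1]{ST1}. The difficulty lies with the $S_4$-fields, for which the earlier power saving of Belabas--Bhargava--Pomerance \cite{BBP} had exponent $23/24$. We obtain Theorem \ref{thm:main} by Mellin inversion from the next result.

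\begin{Theorem}\label{thm:series}
The series $D_\Sigma(s):=\sum_{K\in F(\Sigma)}|\Delta(K)|^{-s}$ continues meromorphically to ${\rm Re}(s)>4/5$. It has at most a simple pole at $1$, at most a double pole at $5/6$, and no other poles. Away from these points it is polynomially bounded on every half-plane ${\rm Re}(s)\geq\sigma_0>4/5$.
\end{Theorem}

\begin{Remark}{\rm
\begin{itemize}
\item[(a)] The proof in \cite{ST1} uses Bhargava's description of nonmaximality modulo $p^2$, a tail estimate for overramified quartic fields, Nakagawa's enumeration of quartic orders \cite{Nak}, and Hough's computation of the Fourier transform of the maximality condition \cite{Hough}. It adds several case analyses and a separate estimate for residues. We need none of these.
\item[(b)] Apart from textbook facts, we quote four results: Bhargava's parametrization of quartic rings, the Bernstein--Sato polynomial of the discriminant, the bound $N_n(X)=O(X)$ for $n\leq4$, and the two-term count of cubic fields. The last serves only to discard the algebras $\Q\times K_3$. They are stated in \S\ref{sec:prelim}, and the proof in \cite{ST1} needs all four as well.
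\item[(c)] As in \cite[Theorem 1]{ST1}, the constants are not made explicit. They are evaluated by separate arguments in \cite[Theorem 2]{ST1} for families consisting of $S_4$-fields. The sequel \cite{ST2} evaluates them for the $S_4$-fields in any family, and rules out the logarithmic term. Both evaluations take the sieve of \cite{ST1} as an input, and we do not reprove them.
\end{itemize}
}\end{Remark}

\section{Outline of the proof}

We keep the basic plan of \cite{ST1}, which is to sieve Shintani zeta functions without knowing their residues. We change the sieve. There are three ingredients.

\begin{enumerate}
\item {\it An identity.} Almost surely, $k$ random elements of a $p$-adic maximal order $\cO$ generate an order. They generate a given order $Q$ with probability $[\cO:Q]^{-k}P_Q(p^{-k})$, where the polynomial $P_Q$ depends only on $Q/pQ$. These probabilities sum to $1$. Replacing $k$ by $2s$, we see that the count of all orders, weighted by $\prod_pP_Q(p^{-2s})$, is the count of maximal orders. The case $k=2$ also gives the only upper bound on suborders that we need.
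\item {\it The size of the weights.} The coefficients of $P_Q$ are bounded unless $p\mid\Delta(Q)$, and are $O(p)$ unless $Q=\Z_p+pQ'$. On average over the modulus, they are therefore controlled by the divisor bound.
\item {\it The Fourier transforms of the weights.} After a small adjustment, the coefficient of $p^{-2s}$ is a sum of characteristic functions of subspaces, so its transform can be read off. For everything else, Parseval's identity is enough.
\end{enumerate}

The polynomial $P_Q$ is an analogue of Hall's Eulerian function of a finite group \cite{Hall}; see \cite{Mann} for profinite groups and \cite{KMP} for the probability of generating an algebra. For cubic rings our identity reduces to the discriminant-reducing identity of \cite[\S9]{BST}, which also underlies the improved cubic error terms in \cite{BTT,Ahl}. In the quartic case, its linear term plays the role of the index-$p$ switching correspondence of \cite[\S10]{ST1}. What we add is an exact description of all the remaining terms by functions modulo~$p$.

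\subsection*{Outline of the paper}

Part II contains the quoted results (\S\ref{sec:prelim}), the identity (\S\ref{sec:random}), and a convexity bound for Shintani zeta functions (\S\ref{sec:convex}). In Part III we construct the sieve weights (\S\ref{sec:switch}), estimate them (\S\ref{sec:est}), and prove the two theorems (\S\ref{sec:sieve}).

\part{Setup}

\section{Preliminaries}\label{sec:prelim}

Rings are commutative with $1$, and subrings contain $1$. We write $\sigma={\rm Re}(s)$, and $\sigma_1(n)$ for the sum of the divisors of $n$. Implied constants may depend on $\Sigma$, $\psi$ and the parameters $\epsilon$, $\kappa$, $\sigma_0$, but on nothing else.

\subsection{The parametrization of quartic rings}

Let $V(R)$ be the set of pairs $x=(A,B)$ of ternary quadratic forms over $R$. Outside characteristic $2$ we identify forms with their Gram matrices. The group $\wt G:=\GL_2\times\GL_3$ acts on $V$: the first factor takes linear combinations of $A$ and $B$, and the second sends $A$ to $g_3Ag_3^T$. The discriminant $\Delta(x)$ of the binary cubic form $4\det(v_1A+v_2B)$ has degree $12$ and satisfies
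\begin{equation*}
\Delta(gx)=\chi(g)\Delta(x),\qquad\chi(g):=\det(g_2)^6\det(g_3)^8.
\end{equation*}
The character $\chi$ is also the determinant of $g$ on $V$. Put $G:=\GL_2\times\SL_3$ and $\Gamma:=G(\Z)$.

An {\it order} will mean a subring $Q$ of finite index in the ring of integers $\cO_K$ of an \'etale quartic $\Q$-algebra $K$. Its {\it content} $\ct(Q)$ is the largest $n$ such that $Q=\Z+nQ'$ for an order $Q'$, and $Q$ is {\it primitive} if $\ct(Q)=1$. The map $Q'\mapsto\Z+nQ'$ is injective. It multiplies the content by $n$ and the index by $n^3$. We call $(A,B)\in V(\F_p)$ {\it primitive} if $A$ and $B$ are linearly independent.

The following is Bhargava's parametrization \cite[Theorem 1, Corollary 4 and \S3]{HCL3}; see \cite{Wood} for base rings other than $\Z$.

\begin{theorem}\label{th:param}
Let $R$ be a principal ideal domain. Attached to each $x=(A,B)\in V(R)$ is an $R$-algebra $Q_x$, free of rank $4$, with an identification $Q_x/R=R^3$ written $\alpha\mapsto\ol\alpha$. The construction commutes with base change, and the isomorphism class of $Q_x$ depends only on the $\wt G(R)$-orbit of $x$. Moreover:
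\begin{itemize}
\item[{\rm(a)}] We have $\Delta(Q_x)=\Delta(x)$ and, for $\alpha,\beta\in Q_x$,
\begin{equation*}
\det(\ol\alpha,\ol\beta,\ol{\alpha\beta})=\pm\bigl(A(\ol\alpha)B(\ol\beta)-A(\ol\beta)B(\ol\alpha)\bigr).
\end{equation*}
\item[{\rm(b)}] For $x\in V(\Z)$ with $\Delta(x)\neq0$, a prime $p$ divides $\ct(Q_x)$ exactly when $x$ is imprimitive modulo $p$.
\item[{\rm(c)}] An order $Q$ with a chosen basis of $Q/\Z$ arises from exactly $\sigma_1(\ct(Q))$ orbits of $\SL_2(\Z)$ on $V(\Z)$. The element $(g_2,g_3)\in\Gamma$ changes the basis by $\det(g_2)g_3$.
\end{itemize}
\end{theorem}

In characteristic $0$, elements with $\Delta\neq0$ have finite stabilizers in $G$. Over $\R$ they form three open $G(\R)$-orbits $V^{(i)}$, $i\in\{0,1,2\}$, on which $Q_x\cong\R^{4-2i}\times\C^i$; see \cite[\S2]{B4}.

\subsection{Shintani zeta functions}

For a $\Gamma$-invariant function $\phi$ on $V(\Z)$, set
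\begin{equation*}
\xi_i(\phi;s):=\sum_{x\in\Gamma\backslash(V(\Z)\cap V^{(i)})}\frac{\phi(x)}{|\Stab_\Gamma(x)|\,|\Delta(x)|^s},\qquad\xi:=\xi_0+\xi_1+\xi_2.
\end{equation*}
The map $(g_2,g_3)\mapsto\det(g_2)g_3$ identifies $\Gamma/\SL_2(\Z)$ with $\GL_3(\Z)$, and $\SL_2(\Z)$ acts freely where $\Delta\neq0$. By Theorem \ref{th:param}(c) and the orbit-stabilizer theorem, the orbits with $Q_x\cong Q$ therefore have total weight $\sigma_1(\ct(Q))/|\Aut(Q)|$. So if $\phi(x)$ depends only on the ring $Q_x$, then
\begin{equation}\label{eq:rings}
\xi(\phi;s)=\sum_K\frac{|\Delta(K)|^{-s}}{|\Aut(K)|}\sum_{Q\subset\cO_K}\frac{\sigma_1(\ct(Q))\,\phi(Q)}{[\cO_K:Q]^{2s}}
\end{equation}
whenever either side converges absolutely. Here $K$ runs over the \'etale quartic $\Q$-algebras.

We use the pairing $[(A,B),(A',B')]:={\rm tr}(AA'+BB')$, which satisfies $[gx,g^{-T}y]=[x,y]$. The dual lattice $V(\Z)^\vee\subset V(\Z)$ consists of the pairs with integral Gram matrices. Its reduction modulo an odd prime $p$ is $V(\F_p)$. If $\phi$ is periodic modulo $q$, put
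\begin{equation*}
\wh\phi(y):=q^{-12}\sum_{x\in V(\Z/q\Z)}\phi(x)e^{2\pi\sqrt{-1}\,[x,y]/q}\qquad(y\in V(\Z)^\vee),
\end{equation*}
and extend $\wh\phi$ by zero to $V(\Z)$. If $\phi$ is $\Gamma$-invariant, then so is $\wh\phi$.

Let $\Delta(\partial)$ be the constant coefficient differential operator with $\Delta(\partial)e^{[x,y]}=\Delta(y)e^{[x,y]}$. The Bernstein--Sato polynomial of $\Delta$ is given in \cite{Kimura}. After shifting the variable by $2$, the result reads as follows.

\begin{theorem}\label{th:b}
On each $V^{(i)}$, the function $\Delta(\partial)|\Delta|^{s-1}$ equals a nonzero constant times $\Pi(s)|\Delta|^{s-2}$, where
\begin{equation*}
\Pi(s):=(s-1)^4(s-\tfrac34)^2(s-\tfrac56)^2(s-\tfrac76)^2(s-\tfrac54)^2.
\end{equation*}
\end{theorem}

\subsection{Known counts of fields}

\begin{theorem}\label{th:counts}
{\rm(a)} We have $N_n(X)=O(X)$ for $n\leq4$.

\noindent{\rm(b)} The number of cubic fields with $|\Delta|\leq X$ and with prescribed completions at finitely many places is $cX+c'X^{5/6}+O(X^{7/9+\epsilon})$, where all the constants depend on the completions.
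\end{theorem}

Part (a) is in \cite{DH} for $n=3$ and in \cite{Baily,B4,BSTTTZ,CDO} for $n=4$. Part (b) is \cite[Theorem 1.3]{TT}. An \'etale algebra is a product of fields, so (a) shows that $\sum_K|\Delta(K)|^{-\kappa}$, taken over \'etale quartic algebras, converges for $\kappa>1$.

\section{Generating orders at random}\label{sec:random}

This section proves the identity behind the sieve, and deduces from it the convergence of the zeta functions.

\subsection{Algebras over $\F_p$}

Let $R$ be a nonzero finite $\F_p$-algebra. For $k\geq1$ and $t=p^{-k}$, let $P_R(t)$ be the probability that $k$ independent uniform elements generate $R$. Every tuple generates exactly one subalgebra, so
\begin{equation}\label{eq:recursion}
\sum_{R'\subset R}t^{\dim R-\dim R'}P_{R'}(t)=1.
\end{equation}
By induction, $P_R$ is a polynomial in $t$ of degree less than $\dim R$ with constant term $1$. Its coefficient of $t$ is minus the number of subalgebras of codimension $1$. For $x\in V(\F_p)$ we write $P_x:=P_{Q_x}$.

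\begin{lemma}\label{lem:P}
Let $p$ be any prime and let $x\in V(\F_p)$.
\begin{itemize}
\item[{\rm(a)}] If $\Delta(x)\neq0$, the coefficients of $P_x$ are $O(1)$.
\item[{\rm(b)}] If $x$ is primitive, the coefficients of $P_x$ are $O(p)$, and $P_x(p^{-2})>0$.
\item[{\rm(c)}] If $x$ is imprimitive, then $P_x(t)=P_0(t)=(1-t)(1-pt)(1-p^2t)$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $Q_x=E\oplus\mathfrak n$, where $\mathfrak n$ is the nilradical and $E=\prod_j\F_{p^{f_j}}$ is the maximal \'etale subalgebra. The $E$-component of $\alpha$ is $\alpha^{p^{12}}$, so it lies in every subalgebra containing $\alpha$. Hence a tuple generates $Q_x$ exactly when its $E$-components generate $E$ and its $\mathfrak n$-components span the $E$-module $\mathfrak n/\mathfrak n^2=\prod_j\F_{p^{f_j}}^{d_j}$. These events are independent, so
\begin{equation}\label{eq:product}
P_x(t)=P_E(t)\prod_j\prod_{0\leq m<d_j}\bigl(1-(p^mt)^{f_j}\bigr),\qquad\text{with}\quad\sum_jf_j(1+d_j)\leq4.
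\end{equation}
The algebra $E$ has at most $15$ subalgebras, so $P_E$ has bounded coefficients by \eqref{eq:recursion}. This proves (a), since there $Q_x=E$. Also $P_E(p^{-2})>0$. Indeed, the affine plane over $\F_p$ has at least four closed points of each degree, so $E$ is a quotient of a polynomial ring in two variables.

Some $d_j$ equals $3$ exactly when $Q_x$ has a square-zero ideal of dimension $3$. We claim that this happens exactly when $x$ is imprimitive. If there is such an ideal, then Theorem \ref{th:param}(a), applied to its elements, shows that $A$ and $B$ are dependent. Conversely, if $x$ is imprimitive, then $Q_x=Q/pQ$ for an order $Q=\Z+pQ'$ by Theorem \ref{th:param}(b), and the image of $pQ'$ is such an ideal. Now \eqref{eq:product} gives (c).

If $x$ is primitive, then every $d_j\leq2$. Equality holds for at most one $j$, which has $f_j=1$. So $P_x$ is the product of $P_E$, some factors $1-t^{f_j}$, and at most one factor $1-pt$. This proves (b).
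\end{proof}

\subsection{The sieve identity}

Fix $K$ and $p$. Let $\cQ_p$ be the set of orders of $p$-power index in $\cO_K$. For $Q\in\cQ_p$, write $[\cO_K:Q]=p^{e(Q)}$ and $P_Q:=P_{Q/pQ}$. Completion identifies $\cQ_p$ with the set of open subrings of $\cO_K\otimes\Z_p$. An arbitrary order in $K$ amounts to a choice of one member of each $\cQ_p$, almost all equal to $\cO_K$. Its index and content are the products of the local ones.

\begin{proposition}\label{prop:identity}
The identity $\sum_{Q\in\cQ_p}t^{e(Q)}P_Q(t)=1$ holds at $t=p^{-k}$ for every $k\geq1$, and also as an identity of power series in $t$.
\end{proposition}

\begin{proof}
Choose $k$ independent Haar-random elements of $\cO_K\otimes\Z_p$. Almost surely the first has a separable characteristic polynomial, so the $\Z_p$-algebra they generate is open. They all lie in $Q\otimes\Z_p$ with probability $p^{-ke(Q)}$. Given this, Nakayama's lemma shows that they generate $Q\otimes\Z_p$ with probability $P_Q(p^{-k})$. This proves the first claim.

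The number of sublattices of index $p^e$ grows at most exponentially in $e$, and only finitely many polynomials $P_Q$ occur. So the series is holomorphic near $t=0$, where the points $p^{-k}$ accumulate. The second claim follows.
\end{proof}

The weights $\sigma_1(\ct(Q))$ in \eqref{eq:rings} are accounted for by subtracting a constant.

\begin{corollary}\label{cor:identity}
As power series in $t$, we have
\begin{equation*}
\sum_{Q\in\cQ_p}\sigma_1(\ct(Q))\,t^{e(Q)}\bigl(P_Q(t)-pt^3P_0(t)\bigr)=1.
\end{equation*}
\end{corollary}

\begin{proof}
The difference $\sigma_1(\ct(Q))-1$ vanishes unless $Q=\Z+pQ'$ for some $Q'\in\cQ_p$. In that case it equals $p\,\sigma_1(\ct(Q'))$, and we have $e(Q)=e(Q')+3$ and $P_Q=P_0$. Hence
\begin{equation*}
\sum_{Q\in\cQ_p}\bigl(\sigma_1(\ct(Q))-1\bigr)t^{e(Q)}P_Q(t)=pt^3P_0(t)\sum_{Q'\in\cQ_p}\sigma_1(\ct(Q'))\,t^{e(Q')}.
\end{equation*}
Now add Proposition \ref{prop:identity}.
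\end{proof}

\begin{corollary}\label{cor:conv}
For $\kappa>1$ we have $\xi(\ct^2;\kappa)<\infty$. In particular, $\xi_i(\phi;s)$ converges absolutely for $\sigma>1$ when $\phi$ is bounded.
\end{corollary}

\begin{proof}
For primitive $Q\in\cQ_p$, Lemma \ref{lem:P}(b) shows that $P_Q(p^{-2})$ is positive and equal to $1+O(1/p)$. It takes finitely many values for each $p$, so it is at least $(1+C/p)^{-1}$ for an absolute constant $C$. Proposition \ref{prop:identity} with $k=2$ now gives $\sum p^{-2e(Q)}\leq1+C/p$, the sum being over primitive $Q\in\cQ_p$. The term $Q=\cO_K$ is $1$, and therefore $\sum p^{-2\kappa e(Q)}\leq1+Cp^{1-2\kappa}$. Every order is uniquely $\Z+nQ'$ with $Q'$ primitive, so \eqref{eq:rings} yields
\begin{equation*}
\xi(\ct^2;\kappa)\leq\sum_K|\Delta(K)|^{-\kappa}\cdot\sum_{n\geq1}\sigma_1(n)n^{2-6\kappa}\cdot\prod_p(1+Cp^{1-2\kappa}).
\end{equation*}
All three factors are finite.
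\end{proof}

\section{A convexity bound for Shintani zeta functions}\label{sec:convex}

We now continue the zeta functions, with a bound that is uniform in $\phi$. The argument is that of Sato--Shintani \cite{SS}, including their use of $\Delta(\partial)$ to remove the singular terms. We split the zeta integral at a variable point in order to get the bound directly.

\begin{proposition}\label{prop:convex}
Let $\phi$ be $\Gamma$-invariant and periodic modulo $q$. Then $\Pi(s)\xi_i(\phi;s)$ continues holomorphically to $\sigma>0$. Fix $0<\sigma_0<1<\kappa\leq2$. For all $\sigma\geq\sigma_0$ and $T\geq1$, we have
\begin{equation*}
\Pi(s)\xi_i(\phi;s)\ll(1+|s|)^{O(1)}\Bigl(T^{\kappa-\sigma_0}\xi(|\phi|;\kappa)+T^{-\sigma_0}q^{12\kappa}\xi(|\wh\phi|;\kappa)\Bigr).
\end{equation*}
\end{proposition}

\begin{proof}
For $\sigma\geq\kappa$ we have $|\xi_i(\phi;s)|\leq\xi(|\phi|;\kappa)$, so assume $0<\sigma\leq\kappa$. The group $G(\R)$ is unimodular, and it acts transitively on $V^{(j)}$ with finite stabilizers, preserving $dz/|\Delta(z)|$. Unfolding therefore gives constants $\nu_j>0$ such that
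\begin{equation}\label{eq:unfold}
\int_{G(\R)/\Gamma}\chi(g)^s\sum_{\substack{x\in V(\Z)\\\Delta(x)\neq0}}\phi(x)F(gx)\,dg=\sum_{j=0}^2\nu_j\,\xi_j(\phi;s)\int_{V^{(j)}}F(z)|\Delta(z)|^{s-1}dz
\end{equation}
for any $F$ for which the right side converges absolutely.

Fix $f_0\in C_c^\infty(V^{(i)})$ with integral $1$, and put $f:=\Delta(\partial)(|\Delta|^{2-s}f_0)$. Then $f$ vanishes where $\Delta=0$. So does its Fourier transform $\wh f$, which is divisible by $\Delta$. In our strip, both functions are at most $(1+|s|)^{O(1)}$ times a constant multiple of $F_0(z):=(1+|z|)^{-25}$. Poisson summation gives
\begin{equation}\label{eq:poisson}
\Theta(g):=\sum_{x\in V(\Z)}\phi(x)f(gx)=\chi(g)^{-1}\sum_{y\in V(\Z)^\vee}\wh\phi(y)\wh f(g^{-T}y/q),
\end{equation}
and only elements of nonzero discriminant contribute to either sum. By Theorem \ref{th:b} and integration by parts, $\int f|\Delta|^{s-1}$ is a nonzero constant times $\Pi(s)$. So for $\sigma>1$, equation \eqref{eq:unfold} shows that $\Pi(s)\xi_i(\phi;s)$ is a fixed multiple of $\int\chi(g)^s\Theta(g)\,dg$.

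We split this integral according to the size of $\chi(g)$. Where $\chi\geq1/T$, we have $|\chi^s|\leq T^{\kappa-\sigma}\chi^\kappa$. Using the first sum in \eqref{eq:poisson}, and \eqref{eq:unfold} with $F=F_0$, this part is
\begin{equation*}
\ll(1+|s|)^{O(1)}T^{\kappa-\sigma}\xi(|\phi|;\kappa).
\end{equation*}
Where $\chi<1/T$, we have $|\chi^{s-1}|\leq T^{-\sigma}\chi^{-\kappa}$. Use the second sum in \eqref{eq:poisson}, and replace $g$ by its inverse transpose, which inverts $\chi$ and preserves $\Gamma$ and $dg$. By \eqref{eq:unfold} with $F(z)=F_0(z/q)$, this part is
\begin{equation*}
\ll(1+|s|)^{O(1)}T^{-\sigma}q^{12\kappa}\xi(|\wh\phi|;\kappa).
\end{equation*}
Both bounds are finite by Corollary \ref{cor:conv}. The integrand is holomorphic in $s$, and we have dominated it locally uniformly on the whole strip. So the integral provides the continuation.
\end{proof}

\part{The Sieve}

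\section{Subalgebras and switching correspondences}\label{sec:switch}

In this section and the next, $p$ is an odd prime. Let $v$ run over $\P^1(\F_p)$, and let $w$ and $\ell$ run over the points and lines of $\P^2(\F_p)$. The {\it members} of $x=(A,B)\in V(\F_p)$ are the forms $x_v:=v_1A+v_2B$. We define five $\wt G(\F_p)$-invariant functions:
\begin{align*}
M_p(x)&:=\#\{(v,\ell):x_v|_\ell=0\},\\
L_p(x)&:=\#\{\ell:A|_\ell=B|_\ell=0\},&W_p(x)&:=\#\{w:A(w)=B(w)=0\},\\
M_p^*(x)&:=\#\{(v,w):x_v=0,\ Aw=Bw=0\},&J_p(x)&:=\#\{(v,w):x_vw=0\}.
\end{align*}
Here $A(w)$ is the value of the form, while $Aw=0$ means that $w$ lies in the kernel of the Gram matrix. We also regard these as functions on $V(\Z)$. A squarefree subscript denotes a product, so that $M_a=\prod_{p\mid a}M_p$.

\begin{lemma}\label{lem:lines}
The coefficient of $t$ in $P_x(t)$ is $-M_p(x)+pL_p(x)$.
\end{lemma}

\begin{proof}
We must count the three-dimensional subalgebras of $Q_x$. The three-dimensional subspaces containing $1$ are the preimages $R_\ell$ of the lines $\ell$, viewed as planes in $Q_x/\F_p$. If $R_\ell$ is a subalgebra, then $\det(\ol\alpha,\ol\beta,\ol{\alpha\beta})=0$ for all $\alpha,\beta\in R_\ell$. The converse also holds: for a basis $1,\alpha,\beta$ of $R_\ell$, this condition puts $\alpha\beta$, $\alpha(\alpha+\beta)$ and $\beta(\alpha+\beta)$ in $R_\ell$.

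By Theorem \ref{th:param}(a), the condition says that the vectors $(A(u),B(u))$, for $u\in\ell$, are pairwise dependent. Equivalently, some member vanishes on $\ell$. Such a line is counted once by $M_p$, unless all $p+1$ members vanish on it. So there are $M_p-pL_p$ subalgebras.
\end{proof}

The next lemma uses switching in the sense of \cite[\S9]{BST}. A switch leading to the same function $J_p$ appears in \cite[\S11]{ST1}.

\begin{lemma}\label{lem:switch}
Let $\phi$ be a bounded function on $V(\Z)$ which takes equal values on $\wt G(\Z[1/p])$-equivalent elements. For $\sigma>1$, we have
\begin{equation*}
\xi_i(\phi L_p;s)=p^{-4s}\xi_i(\phi W_p;s),\qquad\xi_i(\phi M_p^*;s)=p^{-6s}\xi_i(\phi J_p;s).
\end{equation*}
\end{lemma}

\begin{proof}
Each of the four functions counts the elements $z$ of a transitive $\Gamma$-set for which $x$ lies in a certain lattice $V_z$. Fix one $z$, with stabilizer $\Gamma_z$. The corresponding zeta function is then the sum of $\phi(x)|\Stab_{\Gamma_z}(x)|^{-1}|\Delta(x)|^{-s}$ over $\Gamma_z\backslash(V_z\cap V^{(i)})$. So it suffices to find $\gamma\in\wt G(\Z[1/p])$ with $\gamma V_z=V_{z'}$ and $\gamma\Gamma_z\gamma^{-1}=\Gamma_{z'}$, and with $\chi(\gamma)=p^{-4}$ or $p^{-6}$ respectively.

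For the first identity, take $z=\{u_3=0\}$, $z'=(0:0:1)$ and $\gamma=(p^{-1}I,\diag(1,1,p))$. The lattice $V_z$ is defined by the coefficients of $u_1^2$, $u_1u_2$, $u_2^2$ in both forms being divisible by $p$. The lattice $V_{z'}$ is defined by those of $u_3^2$ being divisible by $p$. The element $\gamma$ divides the former coefficients by $p$, multiplies the latter by $p$, and fixes the rest. The group $\Gamma_z$ is defined by the entries $(1,3)$ and $(2,3)$ of $g_3$ being divisible by $p$, and $\Gamma_{z'}$ by the entries $(3,1)$ and $(3,2)$. Conjugation by $\gamma$ carries the first group onto the second.

For the second identity, take $z=((0:1),w)$, $z'=((1:0),w)$ and $\gamma=(\diag(1,p^{-1}),I)$. Then $V_z=\{Aw\equiv0,\ B\equiv0\}$ and $V_{z'}=\{Aw\equiv0\}$, while $\gamma(A,B)=(A,B/p)$. Conjugation by $\gamma$ turns divisibility by $p$ of the lower left entry of $g_2$ into that of the upper right entry, as required.
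\end{proof}

We can now define the sieve weights. Put $t=p^{-2s}$, and let $c_2(x)$ and $c_3(x)$ be the coefficients of $t^2$ and $t^3$ in $P_x$. By Lemma \ref{lem:lines}, the weight in Corollary \ref{cor:identity} is
\begin{equation*}
\Phi_p:=P_x(t)-pt^3P_0(t)=1-tM_p+ptL_p+t^2c_2+t^3c_3-pt^3P_0(t).
\end{equation*}
Lemma \ref{lem:switch} will allow us to replace $L_p$ by $t^2W_p$. This turns $\Phi_p$ into
\begin{equation*}
\Psi_p:=1-tM_p+t^2r_p,\qquad r_p:=c_2+tc_3+ptW_p-ptP_0(t).
\end{equation*}
Let $m_p$ be the mean of $r_p$ over $V(\F_p)$, and put $\rho_p:=r_p-m_p$. Both are polynomials in $t$, and
\begin{equation}\label{eq:Psi}
\Psi_p=(1+m_pp^{-4s})-p^{-2s}M_p+p^{-4s}\rho_p.
\end{equation}

\section{Estimates on the sieve weights}\label{sec:est}

A single majorant controls all the weights. Define $h_p$ on $V(\F_p)$ by
\begin{equation*}
h_p(x):=\begin{cases}1&\text{if }\Delta(x)\neq0,\\p&\text{if $\Delta(x)=0$ and $x$ is primitive},\\p^3&\text{if $x$ is imprimitive.}\end{cases}
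\end{equation*}
The polynomial $\Delta$ is nonzero modulo $p$, since $\Z^4$ has discriminant $1$. So the second case has density $O(p^{-1})$. The third has density $O(p^{-5})$. Hence $h_p$ has mean $O(1)$ and $h_p^2$ has mean $O(p)$.

\begin{lemma}\label{lem:h}
For $\epsilon>0$, the sum of $n^{-1-\epsilon}\xi(h_n;1+\epsilon)$ over odd squarefree $n$ is finite.
\end{lemma}

\begin{proof}
Let $x\in V(\Z)$ have $\Delta(x)\neq0$. At a prime dividing $\Delta(x)$, the factor $1+h_p(x)p^{-1-\epsilon}$ is at most $2$ if $p\nmid\ct(Q_x)$, and at most $2p^2$ otherwise. By the divisor bound,
\begin{equation*}
\sum_n\frac{h_n(x)}{n^{1+\epsilon}}=\prod_{p>2}\Bigl(1+\frac{h_p(x)}{p^{1+\epsilon}}\Bigr)\ll|\Delta(x)|^{\epsilon/2}\ct(Q_x)^2.
\end{equation*}
Now sum over $x$, using Corollary \ref{cor:conv} with $\kappa=1+\epsilon/2$.
\end{proof}

\begin{lemma}\label{lem:weights}
Uniformly for $\sigma\geq3/4$, we have:
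\begin{itemize}
\item[{\rm(a)}] $M_p,\,J_p,\,\rho_p\ll h_p$, and $m_p\ll1$;
\item[{\rm(b)}] $\wh{M_p}=p^{-3}M_p^*$;
\item[{\rm(c)}] $\wh{\rho_p}\ll p^{-1}$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) The functions $M_p$, $W_p$ and $J_p$ are trivially $O(p^3)$. If $x$ is primitive, then every member is a nonzero conic, and so contains at most two lines and at most $2p+1$ points. Also, at most two members have rank $1$, since any other combination of two independent squares has rank $2$. So all three functions are $O(p)$. If $\Delta(x)\neq0$, then the two conics meet in four geometric points, and there are at most three singular members, each of rank $2$. So all three functions are $O(1)$. Thus $M_p,W_p,J_p\ll h_p$.

Lemma \ref{lem:P} gives $c_2,c_3\ll h_p$. Since $|t|\leq p^{-3/2}$, both $pt$ and $ptP_0(t)$ are bounded. Hence $r_p\ll h_p$, and the bounds on $m_p$ and $\rho_p$ follow.

(b) The function $M_p$ is the sum over $(v,\ell)$ of the characteristic functions of the subspaces $\{x_v|_\ell=0\}$, which have codimension $3$. Each summand has Fourier transform $p^{-3}$ times the characteristic function of the annihilator. For $v=(1:0)$ and $\ell=\{u_3=0\}$, the annihilator is $\{B=0,\ Aw=0\}$ with $w=(0:0:1)$. By equivariance, the annihilator for a general $(v,\ell)$ is the subspace attached to $(v^\perp,\ell^\perp)$ in the definition of $M_p^*$.

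(c) We have $\wh{\rho_p}(0)=0$. By Parseval's identity, $\sum_y|\wh{\rho_p}(y)|^2$ is the mean of $|\rho_p|^2$, which is $O(p)$ by (a). Since $\wh{\rho_p}$ is constant on $\wt G(\F_p)$-orbits, it suffices to show that every nonzero orbit has $\gg p^3$ elements. Such an orbit contains a pair with $A$ diagonal and $a_{11}\neq0$. Substituting $\lambda_1u_1+\lambda_2u_2+\lambda_3u_3$ for $u_1$, with $\lambda_1\neq0$, changes the first row of $A$ into $a_{11}\lambda_1(\lambda_1,\lambda_2,\lambda_3)$. This produces $(p-1)p^2/2$ different rows.
\end{proof}

\section{Carrying out the sieve}\label{sec:sieve}

We may add $2$ and $\infty$ to $S$, allowing every algebra at a new place. By additivity, we may also assume that $\Sigma_\infty=\{\R^{4-2i}\times\C^i\}$. Let $F'(\Sigma)$ be the set of all \'etale quartic $\Q$-algebras satisfying the conditions $\Sigma$.

Call a Dirichlet series {\it admissible} if it converges absolutely for $\sigma>1$, and its product with $(s-1)^4(s-5/6)^2$ continues holomorphically to $\sigma>4/5$ and is polynomially bounded on each half-plane $\sigma\geq\sigma_0>4/5$. Admissible series form a vector space.

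\subsection{Counting \'etale algebras}

\begin{proposition}\label{prop:etale}
The series $\displaystyle D'_\Sigma(s):=\sum_{K\in F'(\Sigma)}\frac{|\Delta(K)|^{-s}}{|\Aut(K)|}$ is admissible.
\end{proposition}

\begin{proof}
Let $\delta_\Sigma$ be the characteristic function of those $x\in V(\Z)$ such that, for each prime $p\in S$, the ring $Q_x\otimes\Z_p$ is the maximal order of an algebra in $\Sigma_p$. The condition at $p$ is $\wt G(\Z_p)$-invariant. Since $\Sigma_p$ is finite, it confines $x$ to a compact open subset of $V(\Z_p)$ on which $\Delta\neq0$. The orbits there are open, because $\dim G=\dim V$ and the stabilizers in $G$ are finite. So $\delta_\Sigma$ is periodic modulo some $q_0$ composed of primes in $S$.

First let $\sigma>2$. Then $\Phi_p-1$ and $\Psi_p-1$ are $O(p^{3-2\sigma})$, so the products below converge absolutely and uniformly on $V(\Z)$. We claim that
\begin{equation*}
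D'_\Sigma(s)=\xi_i\Bigl(\delta_\Sigma\prod_{p\notin S}\Phi_p;s\Bigr)=\xi_i\Bigl(\delta_\Sigma\prod_{p\notin S}\Psi_p;s\Bigr).
\end{equation*}
For the first equality, apply \eqref{eq:rings}. Only $K\in F'(\Sigma)$ contribute. For these, the inner sum is an Euler product whose factors are all $1$, by the definition of $\delta_\Sigma$ for $p\in S$ and by Corollary \ref{cor:identity} for $p\notin S$. For the second equality, replace $\Phi_p$ by $\Psi_p$ one prime at a time using Lemma \ref{lem:switch}, and pass to the limit. Expanding the product by \eqref{eq:Psi}, we get
\begin{equation}\label{eq:sieve}
D'_\Sigma(s)=\sum_{a,b}\frac{\mu(a)Z_{ab}(s)}{a^{2s}b^{4s}}\,\xi_i(\phi_{a,b};s),\qquad\phi_{a,b}:=\delta_\Sigma M_a\rho_b.
\end{equation}
Here $ab$ is squarefree and prime to $S$, and $Z_n(s):=\prod_{p\notin S,\,p\nmid n}(1+m_pp^{-4s})$. By Lemma \ref{lem:weights}(a), the functions $Z_n$ are holomorphic and uniformly bounded on $\sigma>3/4$. Each $\phi_{a,b}$ is a finite combination, with coefficients entire in $s$, of $\Gamma$-invariant functions periodic modulo $q=q_0ab$. So by Proposition \ref{prop:convex}, each term of \eqref{eq:sieve} is holomorphic on $\sigma>3/4$ once multiplied by $\Pi(s)$.

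Now fix a small $\epsilon>0$, and let $\sigma\geq\sigma_0:=4/5+4\epsilon$. Put $\kappa:=1+\epsilon$ and $H(n):=\xi(h_n;\kappa)$. When Lemma \ref{lem:weights} is applied at every prime dividing $ab$, the implied constants multiply to $O((ab)^\epsilon)$. Part (a) thus gives
\begin{equation*}
\xi(|\phi_{a,b}|;\kappa)\ll(ab)^\epsilon H(ab).
\end{equation*}
The local factors of $\phi_{a,b}$ are invariant under scaling by units, so its Fourier transform is the product of theirs. Parts (b) and (c) therefore give $\wh{\phi_{a,b}}\ll b^{\epsilon}a^{-3}b^{-1}M_a^*$. Applying Lemma \ref{lem:switch} at each prime dividing $a$, and then $J_a\ll a^\epsilon h_{ab}$, we obtain
\begin{equation*}
q^{12\kappa}\xi(|\wh{\phi_{a,b}}|;\kappa)\ll(ab)^{12\kappa}\,b^\epsilon a^{-3}b^{-1}\,a^{-6\kappa}\,\xi(J_a;\kappa)\ll(ab)^{14\epsilon}a^3b^{11}H(ab).
\end{equation*}
We apply Proposition \ref{prop:convex} with $T=a^3b^{11}$. Up to a factor $(1+|s|)^{O(1)}$, the $(a,b)$-term of \eqref{eq:sieve} multiplied by $\Pi(s)$ is
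\begin{equation*}
\ll(ab)^{14\epsilon}\,\frac{(a^3b^{11})^{1-\sigma_0}}{a^{2\sigma_0}b^{4\sigma_0}}\,H(ab)=(ab)^{14\epsilon}a^{3-5\sigma_0}b^{11-15\sigma_0}H(ab)\leq(ab)^{-1-6\epsilon}H(ab).
\end{equation*}
Each $n$ equals $ab$ in $O(n^\epsilon)$ ways, so this is summable by Lemma \ref{lem:h}.

Hence $\Pi(s)D'_\Sigma(s)$ is holomorphic on $\sigma>4/5$ and polynomially bounded on $\sigma\geq\sigma_0$. On the strip $4/5<\sigma\leq11/10$, the factors $s-3/4$, $s-7/6$ and $s-5/4$ of $\Pi$ are bounded away from $0$. To the right of this strip, $D'_\Sigma$ converges absolutely and is bounded. So $D'_\Sigma$ is admissible.
\end{proof}

\subsection{Counting towers of quadratic algebras}

The series $D'_\Sigma$ includes algebras which are not fields, and it gives $D_4$-fields the weight $1/2$. To correct for this, we follow the method of \cite{CDO}; a version with local conditions is due to Durlanik (see \cite[\S1]{ST2}). For an \'etale quadratic $\Q$-algebra $k$ and $\alpha\in k^\times/k^{\times2}$, put $k_\alpha:=k[z]/(z^2-\alpha)$. Define
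\begin{equation*}
E_k(s):=\sum_{\alpha:\ k_\alpha\in F'(\Sigma)}|\Delta(k_\alpha)|^{-s}.
\end{equation*}

\begin{lemma}\label{lem:towers}
The series $E_{\Q^2}$ and $\sum_{k\neq\Q^2}E_k$ are admissible.
\end{lemma}

\begin{proof}
Let $k_S:=\prod_{v\in S}k\otimes\Q_v$, and let $I$ be the group of fractional ideals of $k$ prime to $S$. Consider the natural map
\begin{equation*}
\iota:k^\times/k^{\times2}\longrightarrow k_S^\times/k_S^{\times2}\times I/I^2.
\end{equation*}
Write $\iota(\alpha)=(\eta,\mathfrak a)$, with $\mathfrak a$ a squarefree integral ideal. There are $O(1)$ possible values of $\eta$, and $\eta$ determines whether $k_\alpha\in F'(\Sigma)$. Since $2\in S$, we have $|\Delta(k_\alpha)|=\Delta(k)^2d(\eta)N\mathfrak a$, where the positive integer $d(\eta)$ is the $S$-part of the norm of the relative discriminant.

Elements of $\ker\iota$ have even valuation at every prime. So $|\ker\iota|\leq4|{\rm Cl}(k)[2]|\ll|\Delta(k)|^\epsilon$ by genus theory. The cokernel of $\iota$ is finite. Its characters are the Hecke characters $\theta$ of $k$ which are unramified outside $S$ and satisfy $\theta^2=1$, and their conductors have norm $O(1)$. By orthogonality, $E_k(s)$ is the average over $\theta$ of
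\begin{equation*}
\frac{|\ker\iota|}{|\Delta(k)|^{2s}}\sum_{\eta\ \rm allowed}\frac{\theta(\eta)}{d(\eta)^s}\sum_{\mathfrak a}\frac{\theta(\mathfrak a)}{N\mathfrak a^s}.
\end{equation*}
The sum over $\mathfrak a$ is $L(s,\theta)/\zeta_k(2s)$, with the Euler factors above $S$ removed. For $\sigma\geq4/5$, the convexity bound \cite[\S5.2]{IK} gives $(s-1)^2L(s,\theta)\ll(1+|s|)^3|\Delta(k)|^{1/4}$. So $(s-1)^2E_k(s)$ is holomorphic there, and is
\begin{equation*}
\ll(1+|s|)^3|\Delta(k)|^{-8/5+1/4+\epsilon}.
\end{equation*}
This is summable over $k$.
\end{proof}

\subsection{Proof of Theorems \ref{thm:main} and \ref{thm:series}}

Let $D_3(s)$ be the sum of $|\Delta(K_3)|^{-s}$ over the cubic fields $K_3$ with $\Q\times K_3\in F'(\Sigma)$. Since $7/9<4/5$, it is admissible by Theorem \ref{th:counts}(b) and partial summation. Together with Proposition \ref{prop:etale} and Lemma \ref{lem:towers}, this shows that
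\begin{equation}\label{eq:combination}
D'_\Sigma-D_3-\frac18E_{\Q^2}+\frac14\sum_{k\neq\Q^2}E_k
\end{equation}
is admissible. An algebra $K\in F'(\Sigma)$ occurs in \eqref{eq:combination} with the following weight.
\begin{itemize}
\item An $S_4$- or $A_4$-field has trivial automorphism group and no quadratic subfield. Its weight is $1$.
\item A $D_4$-field has two automorphisms. It is isomorphic to $k_\alpha$ for one field $k$ and two conjugate classes $\alpha$. Its weight is $\frac12+\frac24=1$.
\item An algebra $\Q\times K_3$, with $K_3$ a noncyclic cubic field, has weight $1-1=0$.
\item A product of two nonisomorphic \'etale quadratic algebras has four automorphisms and occurs twice in $E_{\Q^2}$. Its weight is $\frac14-\frac28=0$.
\end{itemize}
The remaining algebras are the Galois quartic fields, the algebras $\Q\times K_3$ with $K_3$ cyclic, and the algebras $k\times k$. Their weights are bounded and their discriminants are squarefull. Each is determined by an abelian field of degree at most $4$, so by the Kronecker--Weber theorem only $O(n^\epsilon)$ of them have discriminant $\pm n$. Thus \eqref{eq:combination} differs from $D_\Sigma$ by a series which converges absolutely for $\sigma>1/2$, and $D_\Sigma$ is admissible.

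Theorem \ref{th:counts}(a) gives $D_\Sigma(\sigma)\ll(\sigma-1)^{-1}$ as $\sigma\to1^+$, so the pole at $1$ is at most simple. This proves Theorem \ref{thm:series}.

Finally, the Mellin transform $\wt\psi(s)=\int_0^\infty\psi(u)u^{s-1}du$ is holomorphic on $\sigma>0$. Integration by parts shows that it decays faster than any power of $|s|$ in vertical strips there, whether or not $\psi(0)=0$. In the formula
\begin{equation*}
N_\Sigma(\psi,X)=\frac1{2\pi\sqrt{-1}}\int_{\sigma=2}D_\Sigma(s)\wt\psi(s)X^s\,ds,
\end{equation*}
we may therefore move the line of integration to $\sigma=4/5+\epsilon$. The pole at $1$ contributes a multiple of $X$. The pole at $5/6$ contributes a linear combination of $X^{5/6}\log X$ and $X^{5/6}$. The remaining integral is $O(X^{4/5+\epsilon})$, and Theorem \ref{thm:main} follows. \hfill$\Box$

\begin{thebibliography}{99}

\bibitem{Ahl} V.~Ahlquist. Averages of Artin characters and their relation to the Davenport--Heilbronn theorem. arXiv:2610.01837.

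\bibitem{Baily} A.~M. Baily. On the density of discriminants of quartic fields. {\it J. Reine Angew. Math.} 315 (1980).

\bibitem{BBP} K.~Belabas, M.~Bhargava, and C.~Pomerance. Error estimates for the Davenport--Heilbronn theorems. {\it Duke Math. J.} 153 (2010).

\bibitem{HCL3} M.~Bhargava. Higher composition laws III: The parametrization of quartic rings. {\it Ann. of Math.} 159 (2004).

\bibitem{B4} M.~Bhargava. The density of discriminants of quartic rings and fields. {\it Ann. of Math.} 162 (2005).

\bibitem{B5} M.~Bhargava. The density of discriminants of quintic rings and fields. {\it Ann. of Math.} 172 (2010).

\bibitem{BSTTTZ} M.~Bhargava, A.~Shankar, T.~Taniguchi, F.~Thorne, J.~Tsimerman, and Y.~Zhao. Bounds on 2-torsion in class groups of number fields and integral points on elliptic curves. {\it J. Amer. Math. Soc.} 33 (2020).

\bibitem{BST} M.~Bhargava, A.~Shankar, and J.~Tsimerman. On the Davenport--Heilbronn theorems and second order terms. {\it Invent. Math.} 193 (2013).

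\bibitem{BTT} M.~Bhargava, T.~Taniguchi, and F.~Thorne. Improved error estimates for the Davenport--Heilbronn theorems. {\it Math. Ann.} 389 (2024).

\bibitem{CDO} H.~Cohen, F.~Diaz y Diaz, and M.~Olivier. Enumerating quartic dihedral extensions of $\Q$. {\it Compositio Math.} 133 (2002).

\bibitem{DH} H.~Davenport and H.~Heilbronn. On the density of discriminants of cubic fields II. {\it Proc. Roy. Soc. London Ser. A} 322 (1971).

\bibitem{Hall} P.~Hall. The Eulerian functions of a group. {\it Quart. J. Math.} 7 (1936).

\bibitem{Hough} R.~Hough. The local zeta function in enumerating quartic fields. {\it J. Number Theory} 210 (2020).

\bibitem{IK} H.~Iwaniec and E.~Kowalski. {\it Analytic Number Theory}. Amer. Math. Soc., 2004.

\bibitem{Kimura} T.~Kimura. The $b$-functions and holonomy diagrams of irreducible regular prehomogeneous vector spaces. {\it Nagoya Math. J.} 85 (1982).

\bibitem{KMP} R.~V. Kravchenko, M.~Mazur, and B.~V. Petrenko. On the smallest number of generators and the probability of generating an algebra. {\it Algebra Number Theory} 6 (2012).

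\bibitem{Mann} A.~Mann. Positively finitely generated groups. {\it Forum Math.} 8 (1996).

\bibitem{Nak} J.~Nakagawa. Orders of a quartic field. {\it Mem. Amer. Math. Soc.} 122 (1996).

\bibitem{SS} M.~Sato and T.~Shintani. On zeta functions associated with prehomogeneous vector spaces. {\it Ann. of Math.} 100 (1974).

\bibitem{ST1} A.~Shankar and J.~Tsimerman. Secondary terms in the counting functions of quartic fields I. arXiv:2503.02381.

\bibitem{ST2} A.~Shankar and J.~Tsimerman. Secondary terms in the counting functions of quartic fields II. arXiv:2508.08527.

\bibitem{TT} T.~Taniguchi and F.~Thorne. Secondary terms in counting functions for cubic fields. {\it Duke Math. J.} 162 (2013).

\bibitem{Wood} M.~M. Wood. Parametrizing quartic algebras over an arbitrary base. {\it Algebra Number Theory} 5 (2011).

\end{thebibliography}
\end{document}
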